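\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\def\ZZ{{\mathbb Z}}\def\RR{{\mathbb R}}\def\QQ{{\mathbb Q}}
\def\Ad{{\mathbb A}}\def\Sp{{\mathbb S}}
\def\dd{{\,\mathrm d}}
\newcommand{\ep}{\varepsilon}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\title{Lattice points in a randomly rotated body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the integer points in the dilates of a fixed smooth star-shaped body of $\RR^d$, $d\ge4$, rotated about the origin. Under an explicit condition on the contact of its boundary with the spheres centred at the origin, we prove that the remainder has the optimal size $R^{(d-1)/2}$ in quadratic mean over the rotations, and that it is $O(R^{d/2+\ep})$ for almost every rotation. No average over translations is taken. The proof uses a large sieve inequality for spherical harmonics, derived from the Rallis inner product formula.
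\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge4$ be an integer, let $\Sp$ be the unit sphere of $\RR^d$, and let $r:\Sp\to(0,\infty)$ be a $C^\infty$ function. We consider the body
\[
\Omega=\{u\theta\colon \theta\in\Sp,\ 0\le u\le r(\theta)\}.
\]
Every smooth convex body with the origin in its interior is of this form. For $R>0$ and $\rho\in G:=\mathrm{SO}(d)$, we set
\begin{equation}\label{defE}
N(R,\rho)=\#(\ZZ^d\cap R\rho\Omega),\qquad E(R,\rho)=N(R,\rho)-\mathrm{vol}(\Omega)R^d .
\end{equation}
Our subject is the size of $E(R,\rho)$ for a typical rotation $\rho$, as $R\to\infty$.

When $\Omega$ is convex with positive Gaussian curvature, Hlawka \cite{Hl} proved that
\begin{equation}\label{hlawka}
E(R,\rho)\ll R^{d-2+\frac2{d+1}}.
\end{equation}
This exponent has since been lowered slightly (see \cite{Guo1}). For ellipsoids with $d\ge5$, G\"otze \cite{Go} reached the exponent $d-2$, which is attained by the ball.

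The typical remainder is expected to be much smaller, of order about $R^{(d-1)/2}$. This goes back to Kendall \cite{Ke}: if the body is also translated at random, then Parseval's formula gives a mean square $O(R^{d-1})$. Varchenko \cite{Va} and Brandolini, Hofmann and Iosevich \cite{BHI} obtained the same bound with no curvature assumption, on average over translations and rotations. Strong bounds are also known when the lattice is deformed. Jarn\'{\i}k \cite{Ja} obtained the exponent $d/2+\ep$ for almost all diagonal ellipsoids, and Schmidt \cite{Sc} obtained it for almost all lattices (see also \cite{Kel} for the mean square).

Much less is known when only rotations are allowed, so that the shapes of the body and of the lattice are both fixed. This problem was studied by Randol \cite{Ran}, Colin de Verdi\`ere \cite{CdV} and Varchenko \cite{Va}. In these works the rotation removes the effect of flat points, and one recovers the exponent of \eqref{hlawka}. Guo \cite{Guo2} then saved a small additional power for almost every rotation of a convex body of finite type. All these exponents exceed $d-2$.

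\bigskip
In this paper we show that rotations alone give Kendall's bound. Some hypothesis is needed, since a ball centred at the origin does not move. We define
\begin{equation}\label{defh}
h=h(\Omega)=\min\big\{\mathrm{rank}\,\mathrm{Hess}\,r(\theta)\colon \theta\in\Sp,\ \nabla r(\theta)=0\big\}.
\end{equation}
Thus, at each $x\in\partial\Omega$ whose normal passes through the origin, at least $h$ principal curvatures differ from those of the sphere of radius $|x|$. One has $h=d-1$ when $r$ is a Morse function. This is the generic case, and it includes the bodies $x_1^{2k}+\dots+x_d^{2k}\le1$ with $k\ge2$. For an ellipsoid centred at the origin one has $h=d-m$, where $m$ is the largest number of equal semi-axes.

With $\dd\rho$ the Haar probability measure on $G$, we introduce the mean and the variance
\begin{equation}\label{defMV}
M(R)=\int_GE(R,\rho)\dd\rho,\qquad V(R)=\int_G|E(R,\rho)-M(R)|^2\dd\rho .
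\end{equation}

\begin{thm}\label{th1}
Let $d\ge4$ and suppose that $h\ge1$. Then, for $R\ge2$, one has
\[
V(R)\ll R^{d-1},\qquad M(R)\ll R^{d-2-h}+R^{(d-h)/2},
\]
where the second bound must be multiplied by $\log R$ when $h=d-4$. In particular, if $h\ge(d-3)/2$ and $(d,h)\ne(5,1)$, then
\begin{equation}\label{kendall}
\int_G|E(R,\rho)|^2\dd\rho\ll R^{d-1}\qquad(R\ge2).
\end{equation}
\end{thm}

We stress that \eqref{kendall} holds for each value of $R$, and that $\Omega$ may be non-convex or have flat parts. By Fubini's theorem and the Borel--Cantelli lemma, \eqref{kendall} implies $\int_1^X|E(R,\rho)|^2\dd R\ll_{\rho,\ep}X^{d+\ep}$ for almost every $\rho$. Our second result concerns all values of $R$ simultaneously.

\begin{thm}\label{th2}
Let $d\ge4$ and suppose that $h\ge1$. For almost every $\rho\in G$ and every $\ep>0$, one has
\[
E(R,\rho)=M(R)+O_{\rho,\ep}\big(R^{d/2+\ep}\big)\qquad(R\ge2).
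\]
In particular, if moreover $h\ge d/2-2$, then $E(R,\rho)\ll_{\rho,\ep}R^{d/2+\ep}$.
\end{thm}

Hence the exponent of Jarn\'{\i}k and Schmidt holds almost everywhere on a single orbit of $G$. We do not reach the exponent $(d-1)/2+\ep$ in Theorem \ref{th2}, and we do not treat the dimensions $2$ and $3$. On the other hand, the next result shows that neither the exponent in \eqref{kendall} nor the thresholds $(d-3)/2$ and $d/2-2$ can be improved.

\begin{thm}\label{th3}
Let $d\ge4$.
\begin{enumerate}[(i)]
\item Suppose that $\Omega$ is convex with positive Gaussian curvature, that $\Omega=-\Omega$, and that $h\ge1$. Then
\[
V(R)\sim\frac{\mathrm{area}(\partial\Omega)}{\pi^2\,\mathrm{area}(\Sp)}\Big(\sum_{\xi\in\ZZ^d\smallsetminus\{0\}}|\xi|^{-d-1}\Big)R^{d-1}\qquad(R\to\infty).
\]
\item Let $\Omega$ be an ellipsoid centred at the origin, with $d/2<m<d$. Then $M(R)\ne o(R^{m-2})$. Consequently \eqref{kendall} fails when $m>(d+3)/2$. When $m>d/2+2$, one has
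\[
0<\limsup_{R\to\infty}R^{2-m}|E(R,\rho)|<\infty
\]
for almost every $\rho$.
\end{enumerate}
\end{thm}

We now outline the argument. Let $\chi$ be the indicator function of $\Omega$. Poisson's formula gives formally
\[
E(R,\rho)=R^d\sum_{\xi\ne0}\widehat\chi(R\rho^{-1}\xi).
\]
Without a translation these terms are not orthogonal, and the task is to prove that they are nearly so.

\medskip
First, we expand $\widehat\chi$ in spherical harmonics. The harmonics of degree $l\ge1$ lead to theta series of weight $l+d/2$. We prove that, in degree $l$, the terms with $|\xi|\asymp K$ are orthogonal up to a factor of about $1+K^2/l$. This is an analogue for $\ZZ^d$ of the large sieve of Deshouillers and Iwaniec \cite{DI}. Theta series are a classical tool for the integer points on one sphere; see \cite{BRS} and \cite{HR} for variances over rotations when $d=3$. Here we need cancellation between different spheres. It comes from a sharp bound for the Petersson norm of each theta series.

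\medskip
Next, we show that small degrees are rare. On the sphere of radius $\lambda$, the degrees $l\le L$ carry at most a proportion of about $L/\lambda$ of the mass of $\widehat\chi$. This is where the hypothesis $h\ge1$ is used. Since $\lambda\asymp RK$, the factor $1+K^2/l$ becomes $1+K/R$, which is enough for Theorem \ref{th1}. For Theorem \ref{th2} this loss is too large when $K>R$, and in that range we apply the large sieve before Poisson summation.

\medskip
The degree $l=0$ gives $M(R)$, which we estimate by the circle method.

\bigskip
Section 3 contains the large sieve inequality, and Section 4 the estimates for oscillating integrals. Section 5 deals with $M(R)$. In Section 6 we bound the dyadic blocks of the Poisson sum. Theorems \ref{th1} and \ref{th3} are proved in Section 7, and Theorem \ref{th2} in Section 8.

\section{Notation}

We write $e(t)=\exp(2\pi it)$, $\widehat F(\xi)=\int F(x)e(-x\cdot\xi)\dd x$, and $x'=x/|x|$ for $x\ne0$. The invariant probability measure on $\Sp$ is $\sigma$. The norms of $L^2(\Sp,\sigma)$ and $L^2(G)$ are written $\|\cdot\|$ and $\|\cdot\|_G$.

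The space of spherical harmonics of degree $l$ is $\mathcal H_l$, its dimension is $D_l$, and $\Pi_l$ is the orthogonal projection on it. We set $\Pi_{\le L}=\sum_{0\le l\le L}\Pi_l$, and we call its range $\mathcal H_{\le L}$. The polynomial $P_l$ is the Gegenbauer polynomial of index $(d-2)/2$, normalised by $P_l(1)=1$.

Implied constants may depend on $d$, $\Omega$ and $\ep$. The small number $\ep>0$ may change from one line to the next. From Section 4 on, we assume that $h\ge1$.

\section{Spherical harmonics at integer points}

\subsection{Averaging over rotations}

The spaces $\mathcal H_l$ are irreducible and pairwise inequivalent under $G$. For $g_1,g_2\in L^2(\Sp)$ and $\theta_1,\theta_2\in\Sp$, Schur's orthogonality relations therefore give
\begin{equation}\label{schur}
\int_Gg_1(\rho^{-1}\theta_1)\overline{g_2(\rho^{-1}\theta_2)}\dd\rho=\sum_{l\ge0}P_l(\theta_1\cdot\theta_2)\langle\Pi_lg_1,\Pi_lg_2\rangle .
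\end{equation}
We begin with an elementary consequence, which is useful for very short sums. The notation $x\parallel y$ means that $x$ and $y$ are collinear, so that $x'\cdot y'=\pm1$.

\begin{lem}\label{short}
Let $K\ge2$, and let $g_n\in L^2(\Sp)$ have mean zero for $1\le n<K^2$. Then, with $x,y$ running over $\ZZ^d$,
\begin{multline*}
\Big\|\sum_{0<|x|<K}g_{|x|^2}(\rho^{-1}x')\Big\|_G^2
=\sum_{\substack{0<|x|,|y|<K\\ x\parallel y}}\int_\Sp g_{|x|^2}(\theta)\overline{g_{|y|^2}\big((x'\cdot y')\theta\big)}\dd\sigma(\theta)\\
+O\Big(K^{2d+2}\max_n\sum_{l\ge1}\frac{\|\Pi_lg_n\|^2}{l}\Big).
\end{multline*}
\end{lem}

\begin{proof}
We expand the square. The collinear pairs give the main term. For each of the $O(K^{2d})$ other pairs, the angle $\alpha$ between $x$ and $y$ satisfies $\sin\alpha\ge K^{-2}$. One has $P_l(\cos\alpha)\ll\min\big(1,(l\sin\alpha)^{-(d-2)/2}\big)$ by \cite[\S7.33]{Sz}, and this is $\ll K^2/l$ since $d\ge4$. We conclude with \eqref{schur} and the Cauchy--Schwarz inequality.
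\end{proof}

\subsection{A formula due to Rallis}

Let $\Ad$ be the ring of ad\`eles of $\QQ$. Let $\mathbf O$ be the orthogonal group of the form $|x|^2/2$ on $\QQ^d$, and let $\mathbf H=\mathrm{SL}_2$. When $d$ is odd, representations of $\mathbf H(\Ad)$ are understood to be genuine representations of the metaplectic double cover. We write $[\mathbf O]=\mathbf O(\QQ)\backslash\mathbf O(\Ad)$, which is compact, and we define $[\mathbf H]$ in the same way. All Haar measures are fixed once and for all.

Let $\omega$ be the Weil representation on the Schwartz space of $\Ad^d$, for the standard additive character. For a Schwartz function $\phi$ and a cusp form $f$ on $[\mathbf H]$, we set
\[
\Theta_\phi(\rho,\gamma)=\sum_{x\in\QQ^d}(\omega(\gamma)\phi)(\rho^{-1}x),\qquad
\Theta(\phi,f)(\rho)=\int_{[\mathbf H]}\Theta_\phi(\rho,\gamma)\overline{f(\gamma)}\dd\gamma .
\]
We quote the following case of the Rallis inner product formula. For $d>6$ see \cite{Ra} and \cite{Li}. For $4\le d\le6$ it rests on the Siegel--Weil formula for anisotropic forms; see \cite{KR}, and \cite[\S11]{GQT} for an account that includes odd $d$.

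\begin{prop}\label{rallis}
Let $\phi=\phi_\infty\otimes\bigotimes_p\mathbf 1_{\ZZ_p^d}$. Let $\pi$ be an irreducible cuspidal representation of $\mathbf H(\Ad)$, holomorphic of weight at least $3$ at infinity. Let $f\in\pi$ be fixed by $\mathbf H(\ZZ_p)$ for every odd $p$. Then
\begin{equation}\label{rip}
\int_{[\mathbf O]}|\Theta(\phi,f)|^2=C_d\,L^{(2)}\big(\tfrac d2-1,\pi\big)\int_{\mathbf H(\RR)\times\mathbf H(\QQ_2)}\langle\omega(\gamma)\phi,\phi\rangle\overline{\langle\pi(\gamma)f,f\rangle}\dd\gamma .
\end{equation}
Here $C_d$ depends only on $d$. The function $L^{(2)}(s,\pi)$ is the standard $L$-function of $\pi$, twisted by the quadratic character of the form, with the factors at $2$ and $\infty$ removed. It has degree $3$ for even $d$ and degree $2$ for odd $d$. Moreover, forms taken from two orthogonal representations have orthogonal lifts.
\end{prop}

For $l\ge1$ and $Y\in\mathcal H_l$, we set $\kappa=l+d/2$. We define $\phi_Y$ as in Proposition \ref{rallis}, with
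\begin{equation}\label{phiY}
\phi_\infty(x)=c_l|x|^lY(x')\exp(-\pi|x|^2),\qquad c_l^2=\frac{2(2\pi)^\kappa}{\mathrm{area}(\Sp)\,\Gamma(\kappa)} .
\end{equation}
This is a lowest weight vector of weight $\kappa$, with $L^2$ norm $\|Y\|$. We write $F_Y=\Theta_{\phi_Y}(1,\cdot)$.

\begin{lem}\label{petersson}
For $l\ge1$ and $Y\in\mathcal H_l$, the function $F_Y$ is a cusp form, and
\[
\int_{[\mathbf H]}|F_Y|^2\ll l^{-1+\ep}D_l\|Y\|^2 .
\]
\end{lem}

\begin{proof}
The quadratic form is anisotropic, so the constant term of $F_Y$ is $(\omega(\gamma)\phi_Y)(0)$. This is a $G$-invariant linear form in $Y$, hence zero.

We may assume that $\|Y\|=1$ and $F_Y\ne0$. Let $f$ be $F_Y$ divided by its $L^2$ norm. We first prove that
\begin{equation}\label{liftnorm}
\int_{[\mathbf O]}|\Theta(\phi_Y,f)|^2\ll l^{-1+\ep}.
\end{equation}
The form $f$ is a finite orthogonal sum of components $f_\pi$ lying in irreducible cuspidal representations. Each $f_\pi$ is holomorphic of weight $\kappa\ge3$. It is fixed by $\mathbf H(\ZZ_p)$ for odd $p$, and by an open subgroup at $2$ that depends only on $d$. By the last assertion of Proposition \ref{rallis}, it suffices to bound the right side of \eqref{rip} for one such component of norm $1$.

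By Deligne's theorem, together with the Shimura correspondence when $d$ is odd, the Satake parameters of $\pi$ have modulus $1$. Hence $|L^{(2)}(\frac d2-1,\pi)|\le\zeta(3/2)^3$ for $d\ge5$. For $d=4$ we have the value at $1$ of the adjoint $L$-function of a holomorphic newform of weight $\kappa$ and bounded level. This is $\ll l^\ep$ by the convexity bound.

For the integral we use the Cartan decompositions. On the real double coset of $\mathrm{diag}(\exp t,\exp(-t))$, with $t\ge0$, the matrix coefficient of $\phi_\infty$ has modulus
\[
\exp(dt/2)\int_{\RR^d}\phi_\infty(x\exp t)\overline{\phi_\infty(x)}\dd x=(\cosh t)^{-\kappa}.
\]
Its integral over $\mathbf H(\RR)$ is therefore a fixed multiple of
\[
\int_0^\infty(\cosh t)^{-\kappa}\sinh(2t)\dd t=\frac2{\kappa-2}.
\]
The $2$-adic double coset of $\mathrm{diag}(2^j,2^{-j})$, with $j\ge0$, has measure $\ll4^j$. On it, the matrix coefficient of $\mathbf 1_{\ZZ_2^d}$ is $\ll2^{-jd/2}$. For $d\ge5$ the sum over $j$ converges with the trivial bound $|\langle\pi(\gamma)f_\pi,f_\pi\rangle|\le1$. For $d=4$ we use that $\pi$ is also tempered at $2$. By \cite{CHH} this gives $\langle\pi(\gamma)f_\pi,f_\pi\rangle\ll(j+1)2^{-j}$, and the sum converges again. This proves \eqref{liftnorm}.

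Now let $Y^*\in\mathcal H_l$ be defined by $\int_{[\mathbf H]}F_Z\overline f=\langle Z,Y^*\rangle$ for all $Z\in\mathcal H_l$. Taking $Z=Y$ shows that $\int_{[\mathbf H]}|F_Y|^2\le\|Y^*\|^2$. For $\rho\in G$ we have $\Theta(\phi_Y,f)(\rho)=\langle Y\circ\rho^{-1},Y^*\rangle$, so Schur's relations give
\[
\frac{\|Y^*\|^2}{D_l}=\int_G|\Theta(\phi_Y,f)(\rho)|^2\dd\rho\ll\int_{[\mathbf O]}|\Theta(\phi_Y,f)|^2 .
\]
The last inequality holds because the lift is right invariant under $\prod_p\mathbf O(\ZZ_p)$, and $G\times\prod_p\mathbf O(\ZZ_p)$ is a fixed compact open subgroup of $\mathbf O(\Ad)$. The lemma now follows from \eqref{liftnorm}.
\end{proof}

\subsection{A large sieve inequality}

For $Y\in\mathcal H_l$ and $n\ge1$, we set
\[
b(n,Y)=n^{-(d-2)/4}\sum_{x\in\ZZ^d,\ |x|^2=n}Y(x').
\]
The passage from a Petersson norm to Fourier coefficients is standard; we follow \cite[Theorem 3.2]{Iw}.

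\begin{lem}\label{rankin}
For $l\ge1$, $Y\in\mathcal H_l$ and $Q\ge1$, one has
\[
\sum_{n\le Q}|b(n,Y)|^2\ll l^\ep D_l\Big(1+\frac Ql\Big)\|Y\|^2 .
\]
\end{lem}

\begin{proof}
On the upper half-plane, with $z=u+iv$, the form $F_Y$ corresponds to
\[
\Phi(z)=c_lv^{\kappa/2}\sum_{n\ge1}b(n,Y)n^{(\kappa-1)/2}\exp(\pi inz).
\]
Its modulus is invariant under a fixed congruence subgroup. The region $0\le u\le2$, $v\ge v_0$ contains $O(1+1/v_0)$ points of any $\mathrm{SL}_2(\ZZ)$-orbit \cite[Lemma 2.10]{Iw}. Hence
\[
\int_{v_0}^\infty\int_0^2|\Phi(z)|^2\frac{\dd u\dd v}{v^2}\ll\Big(1+\frac1{v_0}\Big)\int_{[\mathbf H]}|F_Y|^2 .
\]
By Parseval's formula and \eqref{phiY}, the left side equals
\[
\frac{8\pi}{\mathrm{area}(\Sp)\,\Gamma(\kappa)}\sum_{n\ge1}|b(n,Y)|^2\int_{2\pi nv_0}^\infty t^{\kappa-2}\exp(-t)\dd t .
\]
We choose $v_0=\kappa/(100Q)$. For $n\le Q$ the last integral is $\gg\Gamma(\kappa-1)$, by Chebyshev's inequality for the Gamma distribution. Thus $\sum_{n\le Q}|b(n,Y)|^2\ll(\kappa+Q)\int_{[\mathbf H]}|F_Y|^2$, and we apply Lemma \ref{petersson}.
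\end{proof}

\begin{prop}\label{sieve}
Let $Q\ge1$, and let $g_n\in L^2(\Sp)$ have mean zero for $1\le n\le Q$. Then
\[
\Big\|\sum_{0<|x|^2\le Q}g_{|x|^2}(\rho^{-1}x')\Big\|_G^2\ll\sum_{n\le Q}n^{d/2-1}\sum_{l\ge1}l^\ep\Big(1+\frac Ql\Big)\|\Pi_lg_n\|^2 .
\]
\end{prop}

\begin{proof}
We expand the square with \eqref{schur} and consider a fixed degree $l\ge1$. Let $(Y_j)$ be an orthonormal basis of $\mathcal H_l$. The addition formula reads $D_lP_l(\theta_1\cdot\theta_2)=\sum_jY_j(\theta_1)\overline{Y_j(\theta_2)}$. So the degree $l$ contributes
\[
\frac1{D_l}\sum_i\sum_j\Big|\sum_{n\le Q}n^{(d-2)/4}\langle g_n,Y_i\rangle\,b(n,Y_j)\Big|^2 .
\]
For any complex numbers $w_n$, one has
\[
\sum_j\Big|\sum_{n\le Q}w_nb(n,Y_j)\Big|^2=\sup_{\|Y\|=1}\Big|\sum_{n\le Q}w_nb(n,Y)\Big|^2\ll l^\ep D_l\Big(1+\frac Ql\Big)\sum_{n\le Q}|w_n|^2
\]
by Lemma \ref{rankin}. It remains to sum over $i$ and $l$.
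\end{proof}

\section{Oscillating integrals on the sphere}

\subsection{Sublevel sets}

\begin{lem}\label{sublevel}
Let $0<\delta\le1$.
\begin{enumerate}[(i)]
\item Uniformly for $u\in\RR$, one has $\sigma\{|\log r-u|\le\delta\}\ll\delta^{1/2}$.
\item For $L\ge1$ and $Y\in\mathcal H_{\le L}$, one has
\[
\int_{\{|\nabla r|\le2\delta\}}|Y|^2\dd\sigma\ll\min(1,\delta L)\|Y\|^2 .
\]
In particular $\sigma\{|\nabla r|\le2\delta\}\ll\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $h\ge1$, we can cover $\Sp$ by finitely many coordinate cubes, on each of which $|\partial_1r|\gg1$ or $|\partial_1^2r|\gg1$. We work on a segment parallel to the first axis. There the set in (i) has length $O(\delta^{1/2})$, and the set $\{|\nabla r|\le2\delta\}$ has length $O(\delta)$. On the same segment, $\sup|Y|^2\ll\int(|Y|^2+|Y\partial_1Y|)$. We integrate over the other coordinates and use $\|\nabla Y\|\ll L\|Y\|$.
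\end{proof}

\subsection{Average decay}

We use non-stationary phase in the following form (see the proof of \cite[Theorem 7.7.1]{Ho}). Let $\Psi$ be a fixed smooth real function on a compact manifold, and let $0<\delta\le1$. If $|\nabla\Psi|\gg\delta$ on the support of a smooth function $w$, then
\begin{equation}\label{ipp}
\int w\,e(\lambda\Psi)\ll_j(\lambda\delta)^{-j}\sum_{0\le k\le j}\delta^{k-j}\int|\nabla^kw|\qquad(\lambda>0,\ j\ge0).
\end{equation}
From now on we set
\[
\Psi(\eta,\theta)=-r(\eta)\,\eta\cdot\theta,\qquad I_a(\lambda,\theta)=\int_\Sp a(\eta)e\big(\lambda\Psi(\eta,\theta)\big)\dd\sigma(\eta).
\]
The next lemma is a localised form of the average decay estimates of \cite{Va} and \cite{BHI}.

\begin{lem}\label{decay}
Let $\lambda\ge1$, and suppose that $|\nabla^ka|\ll_k\lambda^{k/2}$ for all $k\ge0$. Then
\[
\|I_a(\lambda,\cdot)\|\ll\lambda^{-(d-1)/2}\big(\|a\|+\lambda^{-1}\big).
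\]
\end{lem}

\begin{proof}
Let $\nu$ be the outer unit normal to $\partial\Omega$ at $r(\eta)\eta$. We insert a fixed smooth partition of unity on $\Sp\times\Sp$, subordinate to the sets $|\theta\cdot\nu|<1/2$ and $|\theta\cdot\nu|>1/4$. On the first set $|\nabla_\eta\Psi|\gg1$, so its contribution is $O_j(\lambda^{-j/2})$ by \eqref{ipp}. The mixed Hessian of $\Psi$ is given by the scalar product between $\nu^\perp$ and $\theta^\perp$, which is non-degenerate on the second set. By H\"ormander's theorem \cite[Chapter IX, \S1.1]{St}, the corresponding operator on $L^2(\Sp)$ has norm $\ll\lambda^{-(d-1)/2}$.
\end{proof}

\subsection{Estimates on harmonics of small degree}

\begin{lem}\label{small}
Let $a,a_1\in C^\infty(\Sp)$ be fixed, and let $\lambda\ge1$. Let $g$ be one of the functions
\[
\lambda^{(d-1)/2}a_1(\theta)I_a(\lambda,\theta),\qquad r(\theta)^{\pm i\lambda}.
\]
Then $\|g\|\ll1$, and for $L,Q\ge1$ one has
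\begin{gather}
\|\Pi_{\le L}g\|^2\ll L\lambda^{-1+\ep},\label{mass}\\
\sum_{l\ge1}\frac{\|\Pi_lg\|^2}l\ll\lambda^{-1+\ep},\qquad
\sum_{l\ge1}l^\ep\Big(1+\frac Ql\Big)\|\Pi_lg\|^2\ll\lambda^{3d\ep}\Big(1+\frac Q\lambda\Big).\label{mass2}
\end{gather}
\end{lem}

\begin{proof}
The bound $\|g\|\ll1$ follows from Lemma \ref{decay}. To prove \eqref{mass} we may therefore assume that $\ep<1/4$ and $L\le\lambda^{1-\ep}$. We set
\[
\delta=\lambda^\ep\max(L/\lambda,\lambda^{-1/2})\le1,
\]
so that
\begin{equation}\label{delta}
\frac{L+\delta^{-1}}{\lambda\delta}\le2\lambda^{-\ep},\qquad \delta\min(1,\delta L)\le L\lambda^{-1+2\ep}.
\end{equation}
Let $\beta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[4,\infty)$. We set
\[
B(\theta)=\beta\big(|\nabla r(\theta)|^2/\delta^2\big),\qquad B^*(\theta)=1-(1-B(\theta))(1-B(-\theta)).
\]
The derivatives of order $k$ of these functions are $\ll_k\delta^{-k}$. Let $Y\in\mathcal H_{\le L}$ with $\|Y\|=1$. We have to bound $\langle g,Y\rangle$, and we note that $\|\nabla^kY\|\ll_kL^k$.

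Consider the first choice of $g$. Then $\langle g,Y\rangle$ is an integral over $\Sp\times\Sp$ with phase $\lambda\Psi$. Let $\alpha$ be the angle between $\eta$ and $\theta$. We have
\[
|\nabla_\theta\Psi|=r(\eta)\sin\alpha,\qquad\nabla_\eta\Psi=-(\cos\alpha)\nabla r(\eta)+O(\sin\alpha).
\]
Since $|\nabla r|$ is a Lipschitz function, it follows that
\[
|\nabla\Psi|\gg\sin\alpha+|\nabla r(\eta)|\gg|\nabla r(\eta)|+\min_\pm|\nabla r(\pm\theta)| .
\]
Hence $|\nabla\Psi|\gg\delta$ on the support of $1-B(\eta)B^*(\theta)$. By \eqref{ipp} and \eqref{delta}, this weight contributes $O(\lambda^{-1})$. By Lemmas \ref{decay} and \ref{sublevel}, the weight $B(\eta)B^*(\theta)$ contributes
\[
\ll\lambda^{(d-1)/2}\|I_{aB}(\lambda,\cdot)\|\,\|B^*Y\|\ll\delta^{1/2}\min(1,\delta L)^{1/2}.
\]
With \eqref{delta}, this gives \eqref{mass}.

For $g=r^{\pm i\lambda}$, the weight $1-B$ contributes $O(\lambda^{-1})$, by \eqref{ipp} with the phase $\pm(\log r)/2\pi$. The weight $B$ contributes $\ll\delta^{1/2}\min(1,\delta L)^{1/2}$, by the Cauchy--Schwarz inequality and Lemma \ref{sublevel}. So \eqref{mass} holds again.

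In both cases we have trivially $\sum_ll^2\|\Pi_lg\|^2\le\|\nabla g\|^2\ll\lambda^{2d}$. Hence
\[
\sum_{l>\lambda^{2d+1}}l\,\|\Pi_lg\|^2\ll\lambda^{-1}.
\]
We split the remaining degrees into dyadic ranges, and we use \eqref{mass} and $\|g\|\ll1$. This gives \eqref{mass2}.
\end{proof}

\section{The mean over the rotations}

For $x\ne0$, the point $\rho^{-1}x'$ is uniformly distributed on $\Sp$. Therefore
\begin{equation}\label{mean}
\int_GN(R,\rho)\dd\rho=\sum_{x\in\ZZ^d}F(|x|^2/R^2),\qquad F(v):=\sigma\{r^2\ge v\}.
\end{equation}
The corresponding integral over $\RR^d$ equals $\mathrm{vol}(\Omega)R^d$.

\subsection{An upper bound}

\begin{lem}\label{upperM}
The bound for $M(R)$ stated in Theorem \ref{th1} holds.
\end{lem}

\begin{proof}
The function $F(v)\exp(2\pi v)$ is integrable on $\RR$, and it is continuous by Lemma \ref{sublevel}. Its Fourier transform is
\[
W(t)=\frac1{2\pi(1-it)}\int_\Sp\exp\big(2\pi(1-it)r^2\big)\dd\sigma\ll(1+|t|)^{-1-h/2}.
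\]
Here we used stationary phase in $h$ suitable variables near each critical point of $r$. By Fourier inversion,
\[
M(R)=\int_\RR W(t)\big(\vartheta(t)^d-\vartheta_0(t)^d\big)\dd t,
\]
where
\[
\vartheta(t)=\sum_{k\in\ZZ}\exp\big(-2\pi(1-it)k^2/R^2\big),\qquad\vartheta_0(t)=R(2-2it)^{-1/2}.
\]
For $|t|\le R$, Poisson's formula gives
\[
\vartheta(t)^d-\vartheta_0(t)^d\ll R^d(1+|t|)^{-d/2}\exp\big(-R^2/(1+t^2)\big).
\]
So this range contributes $O(R^{(d-h)/2})$. The term $\vartheta_0^d$ in the range $|t|>R$ satisfies the same bound.

For $|t|>R$, Dirichlet's theorem gives $t=R^2a/q+u$ with $(a,q)=1$, $1\le q\le2R$ and $|u|\le R/(2q)$. Then $a\ne0$ and $|t|\asymp R^2|a|/q$. The transformation formula of the theta function gives
\[
\vartheta(t)\ll Rq^{-1/2}(1+|u|)^{-1/2}.
\]
We integrate over $u$ and find that the remaining contribution is
\[
\ll\sum_{q\le2R}\sum_{a\ge1}\Big(\frac{R^2a}q\Big)^{-1-h/2}R^dq^{-d/2}\ll R^{d-2-h}\sum_{q\le2R}q^{1+(h-d)/2}.
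\]
This is $\ll R^{d-2-h}+R^{(d-h)/2}$, with an extra factor $\log R$ when $h=d-4$.
\end{proof}

\subsection{A lower bound for ellipsoids}

\begin{lem}\label{lowerM}
For an ellipsoid centred at the origin with $d/2<m<d$, one has $M(R)\ne o(R^{m-2})$.
\end{lem}

\begin{proof}
Write $\Omega=\{\mathcal Q\le1\}$, where $\mathcal Q$ is a quadratic form. After a dilation, we may assume that $1$ is an eigenvalue of $\mathcal Q$ with multiplicity $m$. Let $U\ge1$ and $z=1/U+2\pi i$. By \eqref{mean},
\begin{equation}\label{laplace}
z\int_0^\infty M(\sqrt y)\exp(-zy)\dd y=\sum_{x\in\ZZ^d\smallsetminus\{0\}}\int_\Sp\exp\big(-z|x|^2\mathcal Q(\theta)\big)\dd\sigma(\theta)+O(1).
\end{equation}
The critical manifolds of $\mathcal Q$ on $\Sp$ are the unit spheres of its eigenspaces, and each has a non-degenerate normal Hessian. The one on which $\mathcal Q=1$ has codimension $h=d-m$, and its normal Hessian is constant. The others have larger codimension. Let $n\ge1$ be an integer. Since $e(-n)=1$, stationary phase gives
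\[
\int_\Sp\exp(-zn\mathcal Q)\dd\sigma=Cn^{-h/2}\exp(-n/U)+O\big(n^{-(h+1)/2}\exp(-cn/U)\big),
\]
where $C\ne0$ and $c>0$ depend only on $\mathcal Q$. So the right side of \eqref{laplace} has modulus $\asymp U^{m/2}$ for large $U$. If we had $M(R)=o(R^{m-2})$, the left side would be $o(U^{m/2})$.
\end{proof}

\section{Estimates related to the Poisson sum}

We write $\Delta(R,\rho)=E(R,\rho)-M(R)$, and we set
\[
\chi^\sharp(\xi)=\widehat\chi(\xi)-\int_\Sp\widehat\chi(|\xi|\theta)\dd\sigma(\theta),\qquad
S_K(R,\rho)=R^d\sum_{\substack{\xi\in\ZZ^d\\K\le|\xi|<2K}}\chi^\sharp(R\rho^{-1}\xi).
\]
In the sequel, $K$ runs over the powers $1,2,4,\dots$ of two.

\begin{lem}\label{blocks}
For $R\ge1$, one has
\[
\|S_K(R,\cdot)\|_G^2+K^{-2}\|\partial_RS_K(R,\cdot)\|_G^2\ll(RK)^\ep R^{d-1}\Big(\frac1K+\frac1R\Big).
\]
\end{lem}

\begin{proof}
Let $\dd s$ be the surface measure on $\partial\Omega$. The divergence theorem gives
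\begin{equation}\label{div}
\widehat\chi(\lambda\theta)=\frac i{2\pi\lambda}\sum_{j=1}^d\theta_j\int_{\partial\Omega}\nu_j(x)e(-\lambda\theta\cdot x)\dd s(x)
\end{equation}
and
\[
\partial_R\big(R^d\widehat\chi(R\xi)\big)=R^{d-1}\int_{\partial\Omega}\big(x\cdot\nu(x)\big)e(-R\xi\cdot x)\dd s(x).
\]
With the parametrisation $x=r(\eta)\eta$, these integrals have the form $I_a$ for fixed smooth functions $a$. We apply Proposition \ref{sieve} with $Q=4K^2$, and then \eqref{mass2} with $\lambda=R\sqrt n\asymp RK$. We obtain
\[
\|S_K(R,\cdot)\|_G^2\ll R^{2d}K^d(RK)^{-d-1+\ep}(1+K/R)
\]
and
\[
\|\partial_RS_K(R,\cdot)\|_G^2\ll R^{2d-2}K^d(RK)^{-d+1+\ep}(1+K/R).\qedhere
\]
\end{proof}

Fix a smooth function $\varphi\ge0$, supported in $[-1,1]$, with integral $1$. For a function $A$ of $R$ and for $T\ge1$, we set
\[
A^{[T]}(R)=\int_\RR\varphi(v)A\big(R\exp(v/T)\big)\dd v .
\]

\begin{lem}\label{smooth}
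For $T\ge R\ge1$, uniformly in $\rho$, one has
\[
\Delta^{[T]}(R,\rho)=\sum_{K\le T^{1+\ep}/R}S_K^{[T]}(R,\rho)+O(1).
\]
\end{lem}

\begin{proof}
We have $N^{[T]}(R,\rho)=\sum_{x\in\ZZ^d}w_T(\rho^{-1}x/R)$, where $w_T(0)=1$ and
\begin{equation}\label{wT}
w_T(x)=\int_{T\log(|x|/r(x'))}^\infty\varphi(v)\dd v\qquad(x\ne0).
\end{equation}
This function is smooth, it is supported in a fixed ball, and its derivatives of order $j$ are $\ll_jT^j$. Hence $\widehat{w_T}(\xi)\ll_j(T/|\xi|)^j$. In Poisson's formula, the frequencies with $|\xi|>T^{1+\ep}/R$ therefore contribute $O(1)$. We subtract the mean over $\rho$ from the remaining terms, and the result follows.
\end{proof}

\section{Proof of Theorems 1 and 3}

\subsection{Proof of Theorem \ref{th1}}

In view of Lemma \ref{upperM} and the identity $\int_G|E|^2=V+M^2$, it remains to bound $V(R)=\|\Delta(R,\cdot)\|_G^2$. We may assume that $R$ is large.

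Let $T=R^{10d}$. We have $N(R,\rho)=N^{[T]}(R,\rho)$ unless some $x\in\ZZ^d\smallsetminus\{0\}$ satisfies
\[
\big|\log r(\rho^{-1}x')-\log(|x|/R)\big|\le1/T .
\]
By Lemma \ref{sublevel}, these $\rho$ form a set of measure $\ll R^dT^{-1/2}$. Both counting functions are $O(R^d)$. Hence $\|\Delta(R,\cdot)-\Delta^{[T]}(R,\cdot)\|_G\ll1$.

We apply Lemma \ref{smooth}. Let $K_1\asymp R^{1/(10d)}$ be a power of two. By Lemma \ref{blocks} and Minkowski's inequality, the $O(\log R)$ blocks with $K\ge K_1$ have total norm $\ll R^{(d-1)/2+\ep}K_1^{-1/2}$. By the bound for $\partial_RS_K$, we may replace $S_K^{[T]}$ by $S_K$ in the other blocks at a total cost $O(1)$. Thus
\begin{equation}\label{low}
V(R)^{1/2}=\Big\|R^d\sum_{0<|\xi|<K_1}\chi^\sharp(R\rho^{-1}\xi)\Big\|_G+o\big(R^{(d-1)/2}\big).
\end{equation}

We now use Lemma \ref{short} with $g_n(\theta)=R^d\chi^\sharp(R\sqrt n\,\theta)$. By \eqref{div} and \eqref{mass2}, its error term is $\ll K_1^{2d+2}R^{d-2+\ep}=o(R^{d-1})$. The square of the norm in \eqref{low} is therefore
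\begin{equation}\label{diag}
R^{d-1}\sum_{\substack{0<|\xi|,|\zeta|<K_1\\ \xi\parallel\zeta}}J_R(\xi,\zeta)+o(R^{d-1}),
\end{equation}
where
\[
J_R(\xi,\zeta)=R^{d+1}\int_\Sp\chi^\sharp(R|\xi|\theta)\overline{\chi^\sharp\big((\xi'\cdot\zeta')R|\zeta|\theta\big)}\dd\sigma(\theta).
\]
By \eqref{div} and Lemma \ref{decay}, we have $J_R(\xi,\zeta)\ll(|\xi||\zeta|)^{-(d+1)/2}$. Writing $\xi$ and $\zeta$ as multiples of a primitive vector, we obtain
\begin{equation}\label{conv}
\sum_{\xi\parallel\zeta}(|\xi||\zeta|)^{-(d+1)/2}\le\Big(\sum_{k\in\ZZ\smallsetminus\{0\}}|k|^{-(d+1)/2}\Big)^2\sum_{\xi\ne0}|\xi|^{-d-1}<\infty .
\end{equation}
Hence $V(R)\ll R^{d-1}$.\qed

\subsection{Proof of Theorem \ref{th3}}

Part (ii) follows from Lemma \ref{lowerM}, Theorem \ref{th1} and Theorem \ref{th2}, which is proved in the next section.

For (i), let $H$ be the support function of $\Omega$, and let $\mathcal K(\theta)$ be the Gaussian curvature at the boundary point with normal $\theta$. Since $\Omega=-\Omega$, the classical expansion \cite{Hl} reads
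\[
\widehat\chi(\lambda\theta)=\frac{\cos\big(2\pi\lambda H(\theta)-(d+1)\pi/4\big)}{\pi\,\mathcal K(\theta)^{1/2}\lambda^{(d+1)/2}}+O\big(\lambda^{-(d+3)/2}\big).
\]
By \eqref{div} and \eqref{mass} with $L=1$, the spherical mean of $\widehat\chi$ is $o(\lambda^{-(d+1)/2})$. So $\chi^\sharp$ has the same main term, and it is an even function.

A critical point of $H$ on $\Sp$ corresponds to a normal through the origin, so it is a critical point of $r$. By Lemma \ref{sublevel} these points form a null set. The image of the measure $\mathcal K^{-1}\dd\sigma$ under $H$ is therefore absolutely continuous, and the Riemann--Lebesgue lemma applies. As $R\to\infty$, it gives $J_R(\xi,\zeta)\to0$ when $\zeta\ne\pm\xi$, and
\[
J_R(\xi,\pm\xi)\to\frac{|\xi|^{-d-1}}{2\pi^2}\int_\Sp\frac{\dd\sigma}{\mathcal K}=\frac{\mathrm{area}(\partial\Omega)}{2\pi^2\,\mathrm{area}(\Sp)}|\xi|^{-d-1}.
\]
By \eqref{conv}, we may pass to the limit in \eqref{diag} term by term. Together with \eqref{low}, this proves (i).\qed

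\section{Proof of Theorem 2}

Let $X$ be a large power of two, and set $T_1=X^2$ and $T_2=X^{10d}$. The function $N(R,\rho)$ is non-decreasing in $R$, so
\[
N^{[T_2]}\big(R\exp(-1/T_2),\rho\big)\le N(R,\rho)\le N^{[T_2]}\big(R\exp(1/T_2),\rho\big).
\]
Let $X\le R\le2X$. By \eqref{mean} and Lemma \ref{sublevel}, the mean of $N$ over $G$ varies by $O(X^dT_2^{-1/2})=O(1)$ between $R\exp(-2/T_2)$ and $R\exp(2/T_2)$. Hence
\begin{equation}\label{split}
\sup_{X\le R\le2X}|\Delta(R,\rho)|\le A_1(\rho)+A_2(\rho)+O(1),
\end{equation}
where
\[
A_1(\rho)=\sup_{X/2\le R\le4X}\big|\Delta^{[T_1]}(R,\rho)\big|,\qquad
A_2(\rho)=\sup_{X/2\le R\le4X}\big|\big(\Delta^{[T_2]}-\Delta^{[T_1]}\big)(R,\rho)\big| .
\]

\subsection{Low frequencies}

\begin{lem}\label{A1}
One has $\|A_1\|_G\ll X^{d/2+\ep}$.
\end{lem}

\begin{proof}
Let $\mathcal I=[X/4,8X]$. By Lemma \ref{smooth},
\[
A_1(\rho)\ll1+\sum_{K\le2X^{1+2\ep}}\sup_{R\in\mathcal I}|S_K(R,\rho)| .
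\]
For each $K$ we have
\[
\sup_{\mathcal I}|S_K|^2\le\frac1X\int_{\mathcal I}|S_K|^2\dd R+2\int_{\mathcal I}|S_K\,\partial_RS_K|\dd R .
\]
We integrate over $\rho$, and we use the Cauchy--Schwarz inequality and Lemma \ref{blocks}. The result is
\[
\ll XK\,(XK)^\ep X^{d-1}\Big(\frac1K+\frac1X\Big)=(XK)^\ep X^d\Big(1+\frac KX\Big).
\]
There are $O(\log X)$ values of $K$, so the lemma follows.
\end{proof}

\subsection{High frequencies}

\begin{lem}\label{A2}
One has $\|A_2\|_G\ll X^{d/2+\ep}$.
\end{lem}

\begin{proof}
Set $\psi(u)=\int_{-T_2u}^{-T_1u}\varphi(v)\dd v$. This function is smooth and supported in $|u|\le1/T_1$. Let $C=8(1+\max r)$. By \eqref{wT}, for $R\le4X$,
\[
\big(N^{[T_2]}-N^{[T_1]}\big)(R,\rho)=\sum_{0<|x|\le CX}\psi\Big(\log\frac{R\,r(\rho^{-1}x')}{|x|}\Big).
\]
We write $\psi(u)=\int_\RR\widetilde\psi(t)\exp(itu)\dd t$. The $L^1$ norms of $\psi$, $\psi'$ and $\psi''$ are $O(1/T_1)$, $O(1)$ and $O(T_2)$ respectively. Therefore
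\begin{equation}\label{psi}
\widetilde\psi(t)\ll\min\big(X^{-2},|t|^{-1},T_2t^{-2}\big).
\end{equation}
The variable $R$ now appears only through the factor $R^{it}$. After subtracting the mean over $\rho$, we obtain
\[
A_2(\rho)\le\int_\RR|\widetilde\psi(t)|\,|Z(t,\rho)|\dd t,
\]
where
\[
Z(t,\rho)=\sum_{0<|x|\le CX}|x|^{-it}\Big(r(\rho^{-1}x')^{it}-\int_\Sp r^{it}\dd\sigma\Big).
\]
We apply Proposition \ref{sieve} with $Q=C^2X^2$. For $|t|\ge1$ we use \eqref{mass2} with $\lambda=|t|$, and for $|t|<1$ we use $\|\nabla r^{it}\|\ll1$. This gives
\[
\|Z(t,\cdot)\|_G\ll X^{d/2}(1+|t|)^\ep\Big(1+\frac X{(1+|t|)^{1/2}}\Big).
\]
By Minkowski's inequality and \eqref{psi}, each of the ranges $|t|\le X^2$, $X^2<|t|\le T_2$ and $|t|>T_2$ contributes $O(X^{d/2+\ep})$ to $\|A_2\|_G$.
\end{proof}

\subsection{Completion of the proof}

By Lemmas \ref{A1} and \ref{A2} and Chebyshev's inequality, the set of $\rho$ with $A_1(\rho)+A_2(\rho)>X^{d/2+2\ep}$ has measure $\ll X^{-2\ep}$. This is summable over the powers of two. By \eqref{split} and the Borel--Cantelli lemma, we have $\Delta(R,\rho)\ll_{\rho,\ep}R^{d/2+2\ep}$ for almost every $\rho$. Letting $\ep$ tend to $0$ along a sequence gives the first assertion of Theorem \ref{th2}. The second assertion follows from Lemma \ref{upperM}.\qed

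\end{document}
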